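# The largest degree of a log terminal Fano variety of given index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borisov proved that log terminal Fano threefolds of fixed index $q$ form a bounded family. We show that for every $q$ the largest anticanonical degree in this family is exactly $2(q+1)^2(q^2+q+1)^2/q^2$. The same bound holds for all $1/q$-lc Fano threefolds. In every higher dimension we determine the exact maximum for all sufficiently large $q$.

## 1. Introduction

We work over $\mathbb C$. The *index* of a Fano variety $X$ is the least positive integer $q$ such that $qK_X$ is Cartier. A log terminal variety of index $q$ is $1/q$-lc, that is, all its log discrepancies are at least $1/q$. For real $q\ge1$ put
$$u_1(q)=q,\qquad u_{i+1}=u_i(u_i+1),\qquad \Phi_d(q)=\frac{2u_d(q)^2}{q^{d+1}}.$$
Then $\Phi_d(q)\sim 2q^{2^d-d-1}$ as $q\to\infty$.

### Previous results

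Borisov [Bo] proved that log terminal Fano threefolds of given index are bounded. As he explains, this is equivalent to bounding $(-K_X)^3$. Hacon–McKernan–Xu [HMX] extended boundedness to all dimensions, and Birkar [Bi2] to $\varepsilon$-lc Fano varieties. The best general bounds on the degree are the following.

* For surfaces, the optimal bound is due to Jiang [J1].
* For threefolds, the optimal bound is $72$ in the Gorenstein canonical case (Prokhorov [P1]) and in the canonical case (Jiang–Zhang–Zou [JZZ]).
* For $1/q$-lc threefolds with $q>3$, Jiang–Zou [JZ] proved $(-K_X)^3\le3200q^4$.
* In dimension $d$, Bie–Du–Yu [BDY] proved $(-K_X)^d\le C_d\,q^{2^d-d-1}$. The exponent is optimal, and the constant is not determined.
* For *toric* $1/q$-lc Fano varieties with $d\ge3$ and $q\in\mathbb N$, the optimal bound is $\Phi_d(q)$. See Zou [Zo], and Bäuerle [Bä] for fake weighted projective spaces of index $q$.

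### New results

**Theorem A.** *For every real $q\ge1$, every $1/q$-lc Fano threefold satisfies*
$$(-K_X)^3\le\Phi_3(q)=\frac{2(q+1)^2(q^2+q+1)^2}{q^2}.$$

**Theorem B.** *For every $d\ge2$ there is $q_d$ such that, for every real $q\ge q_d$, every $1/q$-lc Fano variety of dimension $d$ satisfies $(-K_X)^d\le\Phi_d(q)$.*

There is no assumption on the Picard number or on $\mathbb Q$-factoriality.

**Corollary C.** *Let $q\in\mathbb N$, and suppose that $d=3$ or $q\ge q_d$. The largest degree of a $d$-dimensional log terminal Fano variety of index $q$ is exactly $\Phi_d(q)$. This is also the largest degree of a $1/q$-lc Fano $d$-fold.*

*Proof.* We use the known examples [Bä, Zo]. Let $X=\mathbb P(1,1,w_1,\dots,w_{d-1})$ with $w_i=2u_d/(1+u_i)$. We have
$$\sum_{i<d}\frac1{1+u_i}=\frac1q-\frac1{u_d},\qquad \prod_{i<d}(1+u_i)=\frac{u_d}q .$$
So the weights sum to $2u_d/q$, and the degree is $(2u_d/q)^d/\prod w_i=\Phi_d(q)$. The divisor $rK_X$ is Cartier if and only if $q\mid r(1+u_i)$ for all $i<d$. Since $q\mid u_i$, the index is $q$. ∎

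For example, the maxima for threefolds of index $2,3,4$ are $441/2$, $5408/9$ and $11025/8$. For index $4$ the bound of [JZ] is $819200$. We do not make $q_d$ explicit for $d\ge4$, and we do not classify the cases of equality.

### Method

Following Jiang [J2], we pass to a Mori fibre space. For a conic bundle we prove two inequalities involving the same number $a$, which measures the worst rational section. The volume exceeds that of the base by a factor of at most $(1+a)^d/a^{d-1}$, and the base is $\varepsilon^2/(1+a)$-lc. Together they give exactly the recursion defining $\Phi_d$ (§3).

Del Pezzo fibrations of threefolds are treated in §4. In §§5–6 we show that, in any dimension, fibres of dimension at least two give a volume of smaller order. The proof of Theorem A uses neither [Bo] nor [Bi2].

## 2. Preliminaries

Divisors have rational coefficients, $x_+=\max(x,0)$, and $m$ denotes a sufficiently divisible positive integer. Volumes of Weil divisors are defined by the growth of $h^0$. A divisorial valuation is a positive rational multiple of some $\operatorname{ord}_E$.

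For a sub-pair $(Y,B)$, the log discrepancy $A_B(v)$ is homogeneous in $v$. The sub-pair is $\varepsilon$-lc if $A_B(\operatorname{ord}_E)\ge\varepsilon$ for every prime divisor $E$ on or over $Y$. A *CY pair* has $B\ge0$ and $K_Y+B\sim_{\mathbb Q}0$. We use the minimal model program of [BCHM] freely.

We put $\varepsilon=1/q$. By continuity of $\Phi_d$, we may assume $q>1$.

### The canonical bundle formula

Let $f:Y\to Z$ be a contraction of normal projective varieties with $K_Y+B\sim_{\mathbb Q}f^*N$. Assume that $B$ is effective and klt over the generic point of $Z$. For a prime divisor $P$ over $Z$, put
$$\delta(P)=\min\{A_B(v): v \text{ divisorial},\ v|_{\mathbb C(Z)}=\operatorname{ord}_P\}.$$
By the theorem of Kawamata and Ambro [Am], on a sufficiently high model $\mu:Z'\to Z$ we have
$$\mu^*N\sim_{\mathbb Q}K_{Z'}+B_{Z'}+M_{Z'},\qquad B_{Z'}=\sum_P(1-\delta(P))P,\qquad M_{Z'}\text{ nef}.\tag{1}$$
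If $P$ is dominated by a divisor with nonnegative coefficient in $B$, then $\delta(P)\le1$. In particular:

**(C)** If $Z$ is a curve and $0\le B\sim_{\mathbb Q}-K_{Y/Z}+f^*N'$ is klt on the general fibre, then $\deg N'\ge0$.

**Slicing.** The number $\delta(P)$ can be computed over a curve. Take a smooth model $Z'$ containing $P$, and a log resolution $W\to Z'$ of the boundary and the pullback of $P$. Restrict to a general complete intersection curve $C\subset Z'$, near a point $o\in C\cap P$. Coefficients and fibre multiplicities are unchanged, so $\delta(o)=\delta(P)$. The restricted sub-pair has simple normal crossings. It is therefore $\varepsilon$-lc if the horizontal divisors and the divisors dominating $P$ have log discrepancy at least $\varepsilon$.

### Reduction to a Mori fibre space

**Lemma 2.1.** *Let $X$ be an $\varepsilon$-lc Fano $d$-fold. There is an $\varepsilon$-lc CY pair $(X,B_X)$ with the following properties.*

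1. *Every projective crepant model $(Y,B)$ with $B\ge0$ satisfies $(-K_X)^d\le\operatorname{vol}(B)$.*
2. *One such model is a Mori fibre space $f:Y\to Z$ with $Y$ terminal and $\mathbb Q$-factorial.*
3. *Suppose $\dim Z>0$, $0<\delta\le1$, and $\delta(P)\ge\delta$ for all $P$ over $Z$. Then there is a birational contraction $Z\dashrightarrow\bar Z$ to a $\delta$-lc Fano variety.*

*Proof.* Take $B_X=G/m$, with $G\in|-mK_X|$ general and $1/m<\min(\varepsilon,1-\varepsilon)$. On a log resolution of $X$, the divisor $G$ is transverse to the exceptional divisors. So the pair is $\varepsilon$-lc, and every exceptional divisor $E$ over $X$ with $\operatorname{ord}_EG>0$ has log discrepancy at least $1-1/m+\varepsilon>1$.

Let $\tilde X\to X$ be a $\mathbb Q$-factorial terminalization, extracting exactly the exceptional divisors of log discrepancy at most $1$ for $X$. By the above, every divisor with $A_{B_X}\le1$ lies on $\tilde X$. Thus in (1) the map $\tilde X\dashrightarrow Y$ is a birational contraction, and
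$$(-K_X)^d\le\operatorname{vol}(-K_{\tilde X})\le\operatorname{vol}(-K_Y).$$
A $K_{\tilde X}$-MMP gives (2).

The base $Z$ is $\mathbb Q$-factorial and of Fano type [PS, Lemma 2.8]. Let $\bar Z$ be its anticanonical model. Take a high model $\nu:Z'\to\bar Z$ and write $K_{Z'}+\Gamma=\nu^*K_{\bar Z}$. By formula (1), $\Gamma-B_{Z'}$ is $\nu$-nef. Also $\nu_*(B_{Z'}-\Gamma)\ge0$. The negativity lemma gives $\Gamma\le B_{Z'}$, which proves (3). ∎

### Counting sections

The next lemma is a form of the Le Potier–Simpson estimate. Let $Z$ be normal and projective of dimension $n\ge1$. Let $H$ be very ample and put $h=H^n$. Let $g:W\to U$ be a projective contraction of relative dimension $k$, where $W$ is terminal and $U\subset Z$ is open with complement of codimension at least two. Let $C\subset U$ be the intersection of $n-1$ general members of $|H|$, and put $S=g^{-1}(C)$.

**Lemma 2.2.** *Let $L$ be $\mathbb Q$-Cartier on $W$. Suppose that for each $m$ there are $O(m^k)$ real numbers $\mu_{m,i}=O(m)$ with*
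$$h^0(S,mL-jg^*H)\le\sum_i(\mu_{m,i}-jh+1)_+\qquad\text{for all }j\ge0.$$
*Then*
$$h^0(W,mL)\le\frac1{n!\,h^{n-1}}\sum_i(\mu_{m,i})_+^n+O(m^{n+k-1}).$$

*Proof.* For $n=1$, take $j=0$. For $n\ge2$, filter the sections by powers of the ideal $I$ of $S$. The sheaf $I^j/I^{j+1}$ is a sum of $\binom{j+n-2}{n-2}$ copies of $\mathcal O_S(-jg^*H)$. Now use
$$\sum_{j\ge0}\binom{j+n-2}{n-2}(x-jh+1)_+=\frac{x_+^n}{n!\,h^{n-1}}+O(1+|x|^{n-1}).\qquad∎$$

## 3. Conic fibrations

A *conic map* is a dominant rational map $Y\dashrightarrow Z$ of normal projective varieties such that:

* it restricts to a smooth projective morphism with fibres $\mathbb P^1$ between dense open sets;
* every prime divisor of $Z$ is dominated by a prime divisor of $Y$.

Fix a conic map with $n=\dim Z\ge1$. Let $(Y,B)$ be a pair with $B\ge0$ and horizontal coefficients at most $1-\varepsilon$. Let $W\to Y$ be a resolution such that $g:W\to Z$ is a morphism. Assume that the crepant pullback satisfies
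$$K_W+B_W\sim_{\mathbb Q}g^*N$$
for a $\mathbb Q$-Cartier divisor $N$.

Let $1-a$ be the largest coefficient of a component of $B$ mapping birationally to $Z$. Put $a=1$ if there is no such component. Thus $\varepsilon\le a\le1$.

The first estimate refines the bounds of order $\varepsilon^2$ in [HJL, Ch] by keeping track of $a$.

**Proposition 3.1.** *Let $P$ be a prime divisor over $Z$. Suppose that every prime divisor over $Y$ dominating $P$ has log discrepancy at least $\varepsilon$. Then*
$$\delta(P)\ge\frac{\varepsilon^2}{1+a}.$$

*Proof.* By slicing, we may assume that we have an $\varepsilon$-lc sub-pair on a surface over $\mathbb C[[t]]$. Put $\delta=\delta(P)>0$ and $K=\mathbb C((t))$. Choose a coordinate $x$ on the generic fibre $\mathbb P^1_K$ such that $\infty$ has coefficient $1-a$. The rest of the horizontal boundary consists of points $\alpha_j\in\bar K$ with Galois invariant weights $b_j\ge0$, and $\sum b_j=1+a$.

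*Step 1: a monomial minimizer.* The divisorial valuations with $v(t)=1$ are the restrictions of the valuations $v_{\alpha,\rho}$, for $\alpha\in\bar K$ and $\rho\in\mathbb Q$. Here $v_{\alpha,\rho}$ is monomial in $x-\alpha$, with $v(x-\alpha)=\rho$. The form $\frac{dt}t\wedge\frac{dx}{x-\alpha}$ has a simple pole along $v_{\alpha,\rho}$. Hence, for a constant $c$,
$$A_B(v_{\alpha,\rho})=c+\rho-\sum_jb_j\min\{\rho,\operatorname{ord}(\alpha-\alpha_j)\}.\tag{2}$$

Let $v_{\alpha,\theta}$ attain the minimum $\delta$. Put $\rho_0=\min_\sigma\operatorname{ord}(\sigma\alpha-\alpha)$, where $\sigma$ runs over the Galois group. For $\rho>\rho_0$, the disc $\{\operatorname{ord}(x-\alpha)\ge\rho\}$ is disjoint from one of its conjugates. It therefore carries total weight at most $(1+a)/2\le1$. So (2) is nondecreasing for $\rho\ge\rho_0$, and we may assume $\theta\le\rho_0$.

The disc defining $v_{\alpha,\theta}$ now contains all conjugates of $\alpha$. It also contains their average, which lies in $K$. After translating $x$, we may assume $\alpha=0$.

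The function $\rho\mapsto A_B(v_{0,\rho})$ has slopes in $[-a,1]$. For integers $p$ and $r\ge1$, the valuation $rv_{0,p/r}$ is integer valued on $K(x)$. Therefore
$$\varepsilon\le r\delta+\max\{p-r\theta,\ a(r\theta-p)\}.\tag{3}$$
This also holds for $(p,r)=(-1,0)$, because $a\ge\varepsilon$.

*Step 2: Farey approximation.* Consider integer vectors $(p_1,r_1)$, $(p_2,r_2)$ with
$$\eta_1=r_1\theta-p_1\ge0,\qquad\eta_2=p_2-r_2\theta\ge0,\qquad r_1\eta_2+r_2\eta_1=1.$$
Start with $(-1,0)$ and $(\lceil\theta\rceil,1)$. Repeatedly replace one of the two vectors by their sum, so that these conditions persist. Each step increases one $r_i$ and fixes the other.

Put $s_i=r_i\delta/\varepsilon$. Stop as soon as $s_1\ge\frac1{1+a}$ or $s_2\ge\frac a{1+a}$. Since $s_1=0$ initially, at that moment
$$\Big(s_1-\frac1{1+a}\Big)\Big(s_2-\frac a{1+a}\Big)\le0.$$
By (3), $\eta_1\ge\varepsilon(1-s_1)/a$ and $\eta_2\ge\varepsilon(1-s_2)$. Substituting in $r_1\eta_2+r_2\eta_1=1$ gives
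$$\frac\delta{\varepsilon^2}\ge s_1(1-s_2)+\frac{s_2(1-s_1)}a=\frac1{1+a}-\frac{1+a}a\Big(s_1-\frac1{1+a}\Big)\Big(s_2-\frac a{1+a}\Big)\ge\frac1{1+a}.\qquad∎$$

**Proposition 3.2.** *For every ample divisor $H$ on $Z$,*
$$\operatorname{vol}(B)\le\frac{(1+a)^{n+1}}{a^n}\cdot\frac{\big((N-K_Z)\cdot H^{n-1}\big)_+^n}{(H^n)^{n-1}}.$$

*Proof.* By homogeneity we may assume that $H$ is very ample. Let $\Gamma$ be the sum of the exceptional divisors of $W\to Y$. It is vertical over $Z$. Choose $r$ so large that $L=B_W+r\Gamma$ is effective and $H^0(Y,mB)\subset H^0(W,mL)$ for all $m$.

Take $C$, $S$, $h$ as in Lemma 2.2, and put $\kappa=(N-K_Z)\cdot C$. Then $S$ is a smooth surface fibred in rational curves $F$, and
$$B_W|_S\equiv-K_{S/C}+\kappa F.$$
By the second condition on a conic map, $\Gamma|_S$ contains no whole fibre.

Contract $(-1)$-curves in $\Gamma|_S$ and its images for as long as possible, obtaining $S_1$. The remaining components $\Gamma_i$ have negative definite intersection matrix and satisfy $K_{S_1}\cdot\Gamma_i\ge0$.

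Suppose that $0\le D\equiv L|_S-uF$ for some $u$. The pushforward of $D-r\Gamma|_S$ to $S_1$ is effective away from the $\Gamma_i$, and has nonpositive degree on each $\Gamma_i$. By negativity it is effective.

Contract $S_1$ further to a ruled surface $S_2=\mathbb P_C(\mathcal V)$, and let $B_2$ be the pushforward of $B_W|_S$. The preceding paragraph gives
$$0\le B_2\equiv-K_{S_2/C}+\kappa F,\qquad h^0(S,mL-jH)\le h^0(S_2,mB_2-jH).$$

If $\mathcal V$ is semistable, put $e=0$. Otherwise let $\sigma$ be the section with $\sigma^2=-e<0$. By Bertini's theorem, each horizontal component of $B_W$ restricts to an irreducible curve whose degree over $C$ is its degree over $Z$. So $\sigma$ has coefficient at most $1-a$ in $B_2$, and
$$\kappa-e=B_2\cdot\sigma\ge-(1-a)e.$$
In both cases $e\le\kappa_+/a$.

The direct image of $\mathcal O(mB_2)$ is $\operatorname{Sym}^{2m}\mathcal V\otimes(\det\mathcal V)^{-m}$, twisted by a line bundle of degree $m\kappa$. If $e=0$, it is semistable of slope $m\kappa$. Otherwise it is filtered by line bundles of degrees $m\kappa+ie$, for $-m\le i\le m$. A semistable bundle of slope $\mu$ has at most $\operatorname{rank}\cdot(\mu+1)_+$ independent sections. So Lemma 2.2 applies with $\mu_{m,i}=m\kappa+ie$, and gives
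$$\operatorname{vol}(B)\le\frac{n+1}{h^{n-1}}\int_{-1}^1(\kappa_++se)_+^n\,ds.$$
The integral is even and convex in $e$, hence nondecreasing for $e\ge0$. At $e=\kappa_+/a$ it equals $\kappa_+^n(1+a)^{n+1}/((n+1)a^n)$. ∎

**Lemma 3.3.** *Suppose that $d\in\{2,3\}$, or that $d\ge4$ and $q^{d-1}\ge2^{2^{d-1}}$. Then for $1/q\le a\le1$,*
$$\frac{(1+a)^d}{a^{d-1}}\,\Phi_{d-1}\big((1+a)q^2\big)\le\Phi_d(q).$$

*Proof.* The left side is $2u_{d-1}((1+a)q^2)^2/(a^{d-1}q^{2d})$. This is a Laurent polynomial in $a$ with nonnegative coefficients. It is therefore convex, and it suffices to check the endpoints.

At $a=1/q$ we have equality, since $u_{d-1}(q^2+q)=u_d(q)$. The polynomial $u_{d-1}^2$ has degree $2^{d-1}$, so the value at $a=1$ is at most
$$\Big(\frac{2q}{q+1}\Big)^{2^{d-1}}q^{1-d}\,\Phi_d(q).$$
For $d=2,3$ the factor in front of $\Phi_d(q)$ is $(4q/(q+1)^2)^{d-1}\le1$. For $d\ge4$ it is at most $1$ by hypothesis. ∎

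Let $V_d(q)$ be the supremum of the degrees of $1/q$-lc Fano $d$-folds. Suppose that the Mori fibre space of Lemma 2.1 has relative dimension one, and $d\ge2$. By Proposition 3.1, $\bar Z$ is $\varepsilon^2/(1+a)$-lc. Apply Proposition 3.2 to $Y\dashrightarrow\bar Z$ with $N=0$ and $H=-K_{\bar Z}$. This gives
$$(-K_X)^d\le\frac{(1+a)^d}{a^{d-1}}\,V_{d-1}\big((1+a)q^2\big)\quad\text{for some }a\in[1/q,1].\tag{4}$$
Since $V_1=2$, we recover $V_2(q)\le\max\{9,\Phi_2(q)\}$. Hence
$$V_2(q)\le\Phi_2(q)=2(q+1)^2/q\qquad\text{for }q\ge2.\tag{5}$$

## 4. Threefolds

In the next two propositions, $(Y,B)$ is a projective $\mathbb Q$-factorial $\varepsilon$-lc CY threefold and $f:Y\to\mathbb P^1$ is a contraction.

**Proposition 4.1.** *Suppose that the geometric generic fibre of $f$ is smooth and has a morphism onto $\mathbb P^1$ with general fibre $\mathbb P^1$. Then $\operatorname{vol}(B)\le\Phi_3(q)$.*

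*Proof.* Choose a finite cover $T\to\mathbb P^1$ over which this morphism is defined. Let $e$ be its degree and $R$ its ramification divisor, so that $\deg(R-K_T)=2e$. We also write $R$ for pullbacks of $R$.

Let $\pi:Y'\to Y$ be the normalized base change, and put $B'=\pi^*B+R-\operatorname{Ram}(\pi)$. Each ramification index of $\pi$ is at most the corresponding index of $T\to\mathbb P^1$. Hence
$$B'\ge\pi^*B,\qquad K_{Y'}+B'\sim_{\mathbb Q}R,\qquad\operatorname{vol}(B')\ge e\operatorname{vol}(B).$$
The pair $(Y',B')$ is $\varepsilon$-lc over the generic point of $T$.

The map $Y'\dashrightarrow\mathbb P^1\times T$ is a morphism over all but finitely many points of $T$. Over each remaining point, choose one component of the fibre of $Y'$. Its valuation restricts to a divisorial valuation of $\mathbb P^1\times T$. Extract these divisors on a smooth surface, and contract all other components of the same fibres. By Artin's criterion the result is a projective surface $Z\to T$ with rational singularities, so it is $\mathbb Q$-factorial. By construction $Y'\dashrightarrow Z$ is a conic map.

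Let $a$ be the number attached to $B'$ in §3, and put $\delta=\varepsilon^2/(1+a)$. By (1) and Proposition 3.1,
$$L:=R-K_Z\sim_{\mathbb Q}B_Z+M_Z,$$
where $B_Z\ge0$ and its components dominating $T$ have coefficients at most $1-\delta$. The divisor $M_Z$ is nef, being the pushforward of a nef divisor on a surface. In particular $L$ is pseudoeffective.

We have $\inf_H(L\cdot H)^2/H^2\le\operatorname{vol}(L)$, where $H$ runs over ample divisors. If $L$ is big, let $H$ tend to the positive part of its Zariski decomposition. In general, add a small ample divisor to $L$ and pass to the limit. So Proposition 3.2 gives
$$e\operatorname{vol}(B)\le\frac{(1+a)^3}{a^2}\operatorname{vol}(L).$$

We may thus assume that $L$ is big, say $L\sim_{\mathbb Q}A+E$ with $A$ ample and $E\ge0$. For small $\eta>0$,
$$L\sim_{\mathbb Q}(1-\eta)B_Z+\eta E+\big((1-\eta)M_Z+\eta A\big),$$
and the last term is ample. So for every $0<\delta'<\delta$, the class $L$ has an effective representative with horizontal coefficients at most $1-\delta'$. Apply Proposition 3.2 to $Z\to T$ with $N=R$, and let $\delta'\to\delta$. We get
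$$\operatorname{vol}(L)\le2e\,\frac{(1+\delta)^2}\delta=e\,\Phi_2\big((1+a)q^2\big).$$
Lemma 3.3 finishes the proof. ∎

The next proof uses the basis type divisors of Fujita and Odaka, with a uniform estimate in the style of [BJ].

**Proposition 4.2.** *Suppose that a general fibre $F$ is $\mathbb P^2$ and that $B_F=B|_F$ has multiplicity at most $1$ at every point. Then $\operatorname{vol}(B)\le24+48q\le\Phi_3(q)$.*

*Proof.* The second inequality holds because $\Phi_3$ is convex and $\Phi_3(1)=\Phi_3'(1)=72$.

*Step 1: reduction to one valuation.* Write $f_*\mathcal O(-mK_Y)=\bigoplus_{i=1}^r\mathcal O(d_i)$, where $r=\binom{3m+2}2$. Put $\tau_m=\sum(d_i)_+/(mr)$. Then $h^0(-mK_Y)\le r(m\tau_m+1)$, so
$$\operatorname{vol}(B)\le27\limsup\tau_m.$$
We need only consider those $m$ with $\tau_m>2$.

The summands give effective divisors $D_i\sim_{\mathbb Q}-K_Y-(d_i/m)F$, and the curves $mD_i|_F$ are cut out by a basis of the forms of degree $3m$. Let $D$ be the average of the $D_i$, after replacing $D_i$ by $B$ whenever $d_i\le0$. Then $D\sim_{\mathbb Q}-K_Y-\tau_mF$.

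By (C) and inversion of adjunction, $(F,(1-\lambda)B_F+\lambda D_F)$ is not klt for $2/\tau_m<\lambda\le1$. So it is lc but not klt for some $0<\lambda\le2/\tau_m$.

On a smooth surface, a divisor computing the minimal log discrepancy of an lc pair at a point is obtained by a weighted blow-up [Ka]. So we can choose an lc place $v$ which is either the order along a curve, or monomial with weights $(1,s)$, $s\ge1$, in suitable local coordinates. Put $b=v(B_F)$ and $\alpha=A_{B_F}(v)$. Then $\alpha=\lambda(v(D_F)-b)$, so
$$2<\tau_m\le\frac{2(v(D_F)-b)}\alpha.\tag{6}$$

Let $\zeta$ be the supremum of $v(C)/\deg C$ over plane curves $C$. Let $\varphi(u)$ be the volume of the graded series of forms of degree $3m$ with $v\ge mu$. For $u<3\zeta$, its Okounkov body with respect to a linear flag is a convex subset of area $\varphi(u)/2$ of the triangle
$$\Delta=\{y_1,y_2\ge0,\ y_1+y_2\le3\}$$
(see [LM, BJ]). A convex subset of $m\Delta$ contains at most its area plus $cm$ lattice points, for an absolute constant $c$. Hence at most $m^2\varphi(u)/2+cm$ indices $i$ satisfy $v(D_i|_F)\ge u$. Integrating over $b\le u\le3\zeta$ and using (6), we obtain
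$$27\tau_m\le\frac{54I}\alpha+O\Big(\frac\zeta{\alpha m}\Big),\qquad I=\frac19\int_b^\infty\varphi(u)\,du,$$
with an absolute implied constant. It now suffices to prove
$$\zeta\le3q\alpha\qquad\text{and}\qquad27I\le(12+24q)\alpha.\tag{7}$$

*Step 2: $v$ is the order along a curve.* Here $\zeta\le1$, $b=1-\alpha$, $\varepsilon\le\alpha\le1$ and $\varphi(u)\le(3-u)_+^2$. Thus
$$27I\le(2+\alpha)^3\le8+19\alpha\le(19+8q)\alpha,$$
and (7) holds.

*Step 3: $v$ has weights $(1,s)$.* We have $v(C)\le s\operatorname{mult}C$ at the centre of $v$. So $\zeta\le s$, $b\le s$ and $\alpha=1+s-b\ge1$. By (6), $3\zeta\ge v(D_F)>1+s$. Hence $\xi=s/\zeta$ satisfies $1\le\xi<3$.

On the weighted blow-up $\tilde F$, let $\ell$ be the pullback of a line and $E_0$ the exceptional curve. Let $E$ be the multiple of $E_0$ for which strict transforms have class $\tilde C=(\deg C)\ell-v(C)E$. Then
$$E^2=-1/s,\qquad K_{\tilde F}+E_0\equiv-3\ell+(1+s)E.$$
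The pseudoeffective cone is spanned by $E$ and $\ell-\zeta E$. By duality, the nef cone is spanned by $\ell$ and $\ell-\xi E$. Zariski decomposition gives
$$\varphi(u)=9-\frac{u^2}s\quad(0\le u\le3\xi),\qquad\varphi(u)=\frac{(3\zeta-u)^2}{\zeta(\zeta-\xi)}\quad(3\xi<u\le3\zeta).$$
This is twice the area of $\{y\in\Delta:\xi y_1+\zeta y_2\ge u\}$. So $I$ is the average of $(\xi y_1+\zeta y_2-b)_+$ over $\Delta$.

We claim that
$$\zeta\le q(\alpha+2).\tag{8}$$
This is clear if $\zeta\le3$. If $\zeta>3$, then $(\ell-\zeta E)^2<0$. So there is an irreducible plane curve $C$, of degree $e$ say, with $\tilde C\equiv e(\ell-\zeta E)$. We first show
$$e(\zeta-\xi)\le s+3-3\xi.\tag{9}$$
If $e\le\xi$, the left side is at most $s-\xi^2\le s+3-3\xi$. If $e>\xi$, use the subadjunction inequality $(K_{\tilde F}+E_0+\tilde C)\cdot\tilde C\ge-2$. After multiplication by $\xi/e$, it reads $e(\zeta-\xi)\le s+1-3\xi+2\xi/e$. This proves (9).

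Write $B_F=\gamma C+B''$, with $C$ not a component of $B''$. Then $\gamma\le1-\varepsilon$. From $\tilde B''\cdot\tilde C\ge0$ we get $v(B'')\le\xi(3-\gamma e)$. Therefore
$$b\le3\xi+\gamma e(\zeta-\xi)\le3\xi+(1-\varepsilon)(s+3-3\xi).$$
It follows that $\alpha+2\ge\varepsilon(s+3-3\xi)=\varepsilon(\xi(\zeta-3)+3)\ge\varepsilon\zeta$. This proves (8), and with it the first part of (7).

Let $J(\xi,\zeta)$ be the average of $(\xi y_1+\zeta y_2-\xi\zeta)_+$ over $\Delta$. It is convex in each variable separately, and
$$J(1,1)=\tfrac{28}{27},\qquad J(1,3)=J(3,1)=\tfrac43,\qquad J(3,3)=0.$$
So $J\le4/3$ on $[1,3]^2$. For $\xi\ge1$, its slope in $\zeta$ is at most the average of $(y_2-1)_+$, which is $8/27$. Since $b=\xi\zeta-(\alpha-1)$, inequality (8) gives
$$27I\le27(\alpha-1)+36+8\big(q(\alpha+2)-3\big)=(27+8q)\alpha+16q-15.$$
As $\alpha\ge1$, this is at most $(12+24q)\alpha$. ∎

**Proof of Theorem A.** Take $Y\to Z$ as in Lemma 2.1.

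If $\dim Z=0$, then $Y$ is a $\mathbb Q$-factorial terminal Fano threefold of Picard number one. Such a threefold has degree at most $64$ by [Na, P2].

If $\dim Z=2$, apply (4), (5) and Lemma 3.3. Note that $(1+a)q^2\ge q^2+q\ge2$.

If $\dim Z=1$, then $Z=\mathbb P^1$ and the general fibre is a smooth del Pezzo surface. If it is not $\mathbb P^2$, Proposition 4.1 applies. If it is $\mathbb P^2$, Proposition 4.2 applies unless $B$ has multiplicity greater than $1$ along a horizontal curve.

In that last case, the generic blow-up of the curve defines a divisor of log discrepancy less than $1$. Extract this divisor alone [BCHM, Corollary 1.4.3]. The crepant boundary remains effective, and the geometric generic fibre becomes a nontrivial blow-up of $\mathbb P^2$. Now Lemma 2.1(1) and Proposition 4.1 apply. ∎

## 5. Fibres of higher dimension

**Proposition 5.1.** *For every $k\ge1$ there is $c_k\in(0,1)$ with the following properties.*

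1. *Let $F$ be a terminal Fano $k$-fold, $(F,B)$ an $\varepsilon$-lc CY pair, and $0\le D\sim_{\mathbb Q}-K_F$. Then $(F,(1-\lambda)B+\lambda D)$ is klt for $0\le\lambda\le c_k\varepsilon^k$.*
2. *Let $Y\to Z$ be as in Lemma 2.1, of relative dimension $k$. Then $\delta(P)\ge c_k\varepsilon^{k+1}$ for every $P$ over $Z$.*

Estimates of this kind, with exponents $2^k-1$ and $2^k$, appear in [BDY], where characteristic polynomials are also used to handle finite covers. Our proof combines Birkar's use of complements and toroidal models with Dirichlet approximation. We use the following theorems.

* **Boundedness** [Bi2]. Terminal Fano $k$-folds form a bounded family.
* **Global complements** ([Bi1]; see [BLX, Theorem 3.5]). Let $F$ be a klt Fano $k$-fold. Any lc place of an lc CY pair on $F$ is an lc place of an lc pair $(F,\Lambda)$ with $N(K_F+\Lambda)\sim0$. Here $N$ depends only on $k$.
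* **Relative complements** [Bi1, Theorem 1.8]. Let $V$ be of Fano type over a curve $C$, and let $o\in C$. Suppose $E$ is reduced, $(V,E)$ is lc, and $-(K_V+E)$ is nef over $C$. Then over a neighbourhood of $o$ there is an lc pair $(V,\Lambda)$ with $\Lambda\ge E$ and $N(K_V+\Lambda)\sim0$. Here $N$ depends only on $\dim V$.
* **Weak toroidalization** [ADK]. After projective birational modifications of source and target, a dominant morphism becomes a toroidal morphism of smooth varieties with simple normal crossing boundaries. The boundary of the source can be taken to contain the exceptional locus and the preimage of a given proper closed set.

Fix $N=N(k)$ that works for both kinds of complement. We consider a geometrically terminal Fano $k$-fold $F$ over a field $K$, with a divisorial valuation $v$, in two situations.

**(G)** $K=\mathbb C$, and $v$ is an lc place of an lc pair $(F,\Lambda)$ with $N(K_F+\Lambda)\sim0$.

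**(R)** $K=\mathbb C(C)$, and $F$ is the generic fibre of a projective morphism $V\to C$. The valuation $v$ is an lc place of an lc pair $(V,\Lambda)$ with $N(K_V+\Lambda)\sim0$, and $v|_K=\operatorname{ord}_o$. We let $t$ be a local parameter at $o$.

Given a transcendence basis $x=(x_1,\dots,x_k)$ of $K(F)/K$ and $u\in\mathbb Q^k$, define the monomial valuation $v_u$ of $K(x)$ by
$$v_u\Big(\sum a_Ix^I\Big)=\min_I\big(v(a_I)+\langle u,I\rangle\big).$$
Put $\vartheta=\bigwedge d\log x_i$ in case (G), and $\vartheta=d\log t\wedge\bigwedge d\log x_i$ in case (R).

A rational $m$-canonical form $\omega$ defines log discrepancies through the sub-boundary $-\frac1m\operatorname{div}\omega$. These are unchanged when a valuation is extended to a finite field extension. The lc places of a reduced simple normal crossing pair are monomial. So a divisorial valuation of $K(F)$ extending $v|_K$ has log discrepancy zero for $\vartheta$ exactly when it extends some $v_u$.

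**Lemma 5.2.** *There is $r=r(k)$ such that, in both situations, $-rK_F$ is very ample and the following holds. There is a transcendence basis $x$ consisting of quotients of sections of $-rK_F$, with $v|_{K(x)}=v_w$ for some $w\in\mathbb Q^k$.*

*Proof.* Consider case (R). Embed $F$ by $|-r_0K_F|$, where $r_0$ is a fixed multiple of $N$. Choose coordinates so that $r_0\Lambda|_F$ is the first coordinate hyperplane section. By boundedness, this gives a $K$-point of one of finitely many projective Hilbert schemes.

We argue by noetherian induction. Let $T$ be an irreducible closed subset in which the images of such points are dense. It suffices to find one $r$ for the points that land in some dense open set $T^0\subset T$.

Let $\mathcal F\to T$ be the component of the universal family that dominates $T$. Take a toroidalization $(\mathcal W,\Sigma)\to T'$, with $\Sigma$ containing the exceptional locus and the preimage of the hyperplane section. The sheaf $\Omega^1_{\mathcal W/T'}(\log)$ is locally free of rank $k$. Cover $\mathcal W$ by finitely many open sets, on each of which this sheaf has a basis $d\log x_1,\dots,d\log x_k$.

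Choose $T^0$ so small that it is identified with an open subset of the interior of $T'$, and that $\mathcal W\to\mathcal F$ is fibrewise a log resolution over it. Shrinking further, all the finitely many functions $x_i$ are, on every fibre, quotients of nonzero forms of one fixed degree. This determines $r$.

A $K$-point of $T^0$ extends to a morphism $C\to T'$. Shrink $C$ so that $C\setminus\{o\}$ maps to $T^0$. Toroidal morphisms are log smooth. So the base change to $(C,o)$, in the category of fine saturated log schemes, is a toroidal pair $(W,\Sigma_W)$ proper over $C$. Its generic fibre resolves $F$, and its relative log differentials are pulled back from $\mathcal W$.

Near the fibre over $o$, the crepant transform of $\Lambda$ is supported in $\Sigma_W$ and has coefficients at most $1$. Hence $0\le A_{\Sigma_W}(v)\le A_\Lambda(v)=0$. Choose a chart containing the image of the generic point of the centre of $v$. For its functions $x_i$, the form $\vartheta$ generates $K_W+\Sigma_W$ at that point. So $x$ is a transcendence basis, and $v$ has log discrepancy zero for $\vartheta$, as required.

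In case (G), apply this argument to $(F\times\mathbb A^1,\ \Lambda\times\mathbb A^1+F\times0)$, extending $v$ monomially by $v(t)=1$. The map $C\to T'$ is then constant, so the $x_i$ lie in $\mathbb C(F)$. ∎

From now on $c$ denotes positive constants depending only on $k$, and $|\cdot|$ is the maximum norm. For $g\in K(F)^*$, let $\Psi_g(u)$ be the minimum of $\tilde v(g)$ over the extensions $\tilde v$ of $v_u$ to $K(F)$.

**Lemma 5.3.**

1. *If $g$ is a quotient of sections of $-lrK_F$, then $|\Psi_g(u)-\Psi_g(u')|\le cl\,|u-u'|$.*
2. *Let $\omega$ be a rational $m$-canonical form whose sub-boundary $B$ is $\varepsilon$-lc (over $o$, in case (R)) and effective on $F$. Let $j\ge1$ be an integer and $p\in\mathbb Z^k$, with $p\ne0$ in case (G). Then*
$$\varepsilon\le c\,\big(jA_B(v)+|p-jw|\big).\tag{10}$$

*Proof.* (1) Let $\sum_{i=0}^eP_i(x)g^i=0$ be the irreducible polynomial relation over $K$. If $x_s$ occurs in it, its degree in $x_s$ is at most
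$$[K(F):K(g,x_1,\dots,\widehat{x_s},\dots,x_k)]\le l(-rK_F)^k\le cl,$$
by Bézout's theorem. So each function $u\mapsto v_u(P_i)$, for $P_i\neq0$, is $cl$-Lipschitz. The claim follows from the Newton polygon formula
$$\Psi_g(u)=\min_{i<e}\frac{v_u(P_i)-v_u(P_e)}{e-i}.$$

(2) Write $\omega=g\vartheta^m$, and $x_i=s_i/s_i'$ with $s_i,s_i'$ sections of $-rK_F$. On $F$, the form $\vartheta$ has at most simple poles, and they lie along $\sum\operatorname{div}(s_is_i')$. Since $B$ is effective on $F$, we get $\operatorname{div}_Fg\le m\sum\operatorname{div}(s_is_i')$. Thus (1) applies to $g$ with $l=2km$.

Every extension $\tilde v$ of a nontrivial $v_u$ satisfies $A_B(\tilde v)=\tilde v(g)/m$. In particular $\Psi_g(w)\le mA_B(v)$. By (1), some extension $\tilde v$ of $v_{p/j}$ has
$$A_B(\tilde v)\le A_B(v)+c\,|p/j-w|.$$
Its ramification index $e'$ is at most $[K(F):K(x)]\le(-rK_F)^k\le c$. The divisorial valuation $e'j\tilde v$ is integer valued, so its log discrepancy is at least $\varepsilon$. ∎

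**Proof of Proposition 5.1(1).** Suppose the pair is lc but not klt for some $\lambda\le1$, and let $v$ be an lc place. By global complements we are in case (G). Rescale $v$ so that $|w|=1$.

Write $m(B-D)=\operatorname{div}g$. Since $\Psi_g(0)=0$, Lemma 5.3(1) gives $v(D)-v(B)\le c$. Hence
$$A_B(v)=\lambda(v(D)-v(B))\le c\lambda.$$

One coordinate of $w$ is $\pm1$. Let $Q=\lceil2c/\varepsilon\rceil$, with $c$ as in (10). Dirichlet's theorem, applied to the other coordinates, gives $1\le j\le Q^{k-1}$ and $p\ne0$ with $|p-jw|\le1/Q$. Then (10) gives $A_B(v)\ge\varepsilon/(2cQ^{k-1})$. So $\lambda>c_k\varepsilon^k$ for a suitable $c_k$. ∎

**Proof of Proposition 5.1(2).** Slice, and shrink $C$ around $o$. We obtain a log smooth $\varepsilon$-lc sub-pair $(W,B_W)$ over $C$ with $K_W+B_W\sim_{\mathbb Q}0$. Its generic fibre is a crepant resolution of a pair $(F,B_F)$, where $F$ is a geometrically terminal Fano variety.

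Let $E$ be a component of the fibre $W_o$ computing $\delta=\delta(P)$. Put $v=\operatorname{ord}_E/\operatorname{ord}_E(t)$, so that $A_B(v)=\delta$. We show that we are in case (R).

The sub-boundary $\Theta=B_W+\delta W_o$ is lc and has coefficient $1$ along $E$. Fix a small rational $\eta>0$. Choose $G\ge0$ whose support consists of the components of $W_o$ other than $E$, together with the horizontal divisors exceptional over $F$. We choose it so that
$$\Delta=\Theta-\eta W_o+G$$
is a klt boundary with positive coefficients along $G$. Then $\Delta$ is big over $C$, and $K_W+\Delta\sim_{\mathbb Q}G$.

Run a $(K_W+\Delta)$-MMP over $C$. It contracts only components of $G$, and ends with a model $W'$ on which the transform $G'$ is nef over $C$. The horizontal part of $G$ is exceptional over $F$, so $G'$ is vertical by the negativity lemma. Being nef, supported in the fibre and not containing $E$, it vanishes.

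Thus $W'$ is of Fano type over $C$, and its generic fibre is isomorphic to $F$ in codimension one. Let $V$ be its anticanonical model over $C$. The generic fibre of $V$ is $F$, and its fibre over $o$ is supported on $E$. The pair $(V,\Theta_V)$ is lc with $\Theta_V\ge E$. So $(V,E)$ is lc, and $-(K_V+E)$ is ample over $C$. Relative complements now put us in case (R).

With $Q=\lceil2c/\varepsilon\rceil$, Dirichlet's theorem gives $1\le j\le Q^k$ and $p$ with $|p-jw|\le1/Q$. By (10), $\delta\ge\varepsilon/(2cQ^k)\ge c_k\varepsilon^{k+1}$ for a suitable $c_k$. ∎

## 6. Proof of Theorem B

We use induction on $d$. The case $d=2$ is (5). Let $d\ge3$. By induction, $V_n(Q)=O(Q^{2^n-n-1})$ for $1\le n<d$. All implied constants below depend only on $d$.

Take $f:Y\to Z$ as in Lemma 2.1, and put $n=\dim Z$ and $k=d-n$.

**Case $k=1$.** For large $q$ we have $(1+a)q^2\ge q_{d-1}$. Then (4), the induction hypothesis and Lemma 3.3 give $(-K_X)^d\le\Phi_d(q)$.

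**Case $n=0$.** Here $Y$ is a terminal Fano variety, so $(-K_X)^d=O(1)$ by [Bi2].

**Case $k\ge2$ and $n\ge1$.** By Proposition 5.1(2) and Lemma 2.1(3), $\bar Z$ is a $c_k\varepsilon^{k+1}$-lc Fano variety. The map $Z\dashrightarrow\bar Z$ is an isomorphism over an open set $U\subset\bar Z$ whose complement has codimension at least two.

We apply Lemma 2.2 to $f^{-1}(U)\to U$, with $L=-K_Y$ and $H$ a very ample multiple of $-K_{\bar Z}$. Put $\kappa=-K_{\bar Z}\cdot C$, so that $\kappa^n/h^{n-1}=(-K_{\bar Z})^n$. Fix a rational $\lambda$ with $c_k\varepsilon^k/2\le\lambda\le c_k\varepsilon^k$.

Suppose that $0\le D\sim_{\mathbb Q}L|_S-f^*M$ for a divisor $M$ on $C$. By Proposition 5.1(1), $(1-\lambda)B|_S+\lambda D$ is klt on a general fibre $F$. By (C), $\deg M\le\kappa/\lambda$.

So the bundle $f_*\mathcal O_S(mL)$ has no sections after twisting down by any divisor of degree greater than $m\kappa/\lambda$. Twisting down one point at a time gives
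$$h^0(S,mL-jH)\le h^0(F,-mK_F)\,\big(m\kappa/\lambda-jh+1\big)_+.$$
Lemma 2.2 now yields
$$(-K_X)^d\le\binom dk(-K_F)^k\,\lambda^{-n}\,(-K_{\bar Z})^n=O\big(q^{kn+(k+1)(2^n-n-1)}\big)=O\big(q^{(k+1)2^n-d-1}\big).$$
For $k\ge2$ we have $(k+1)2^n\le\frac34\,2^d$.

In the last two cases, therefore, $(-K_X)^d=O(q^{\frac34 2^d-d-1})$. This is smaller than $\Phi_d(q)\sim2q^{2^d-d-1}$ once $q$ is large. ∎
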